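# The standard adaptive loop is instance optimal for finite elements and hierarchical splines in any dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the loop SOLVE → ESTIMATE → MARK → REFINE for a coercive second-order elliptic problem, discretized by Lagrange finite elements or hierarchical B-splines of any fixed degree in any dimension. We prove that the loop reaches every tolerance for the total error with at most a constant times the smallest possible number of elements. The constant is independent of the tolerance and the right-hand side. This holds for Dörfler marking with every θ∈(0,1) and for unmodified maximum marking with every μ∈(0,1]. No coarsening and no interior node property are needed, and one may mark B-splines instead of elements. The proof rests on a locality estimate for the residual indicators that is uniform over all admissible meshes.

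## 1. Introduction

Actis, Morin and Pauletti [AMP] developed function-based refinement of hierarchical splines and proved a closure estimate for it, as a step toward optimality of the adaptive loop. Optimality has two standard meanings.

- *Rate optimality*: if the best meshes with $N$ elements have error $O(N^{-s})$, so do the adaptive meshes.
- *Instance optimality*: for every right-hand side, every adaptive mesh is as accurate as any mesh that has fewer elements by a fixed factor.

The second implies the first, and it also governs the preasymptotic range. In both, the error is the total error, that is, energy error plus oscillation.

**Previous results.**

- Binev, Dahmen and DeVore [BDD] obtained optimality by adding a coarsening step.
- Without coarsening, Dörfler marking with small θ is rate optimal [S07, CKNS, CFPP]. For hierarchical splines this is due to Buffa and Giannelli [BG] and to Gantner, Haberlik and Praetorius [GHP].
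- The usual axioms of adaptivity cannot remove the restriction on θ [DK]. Diening and Storn [DS] recently proved rate optimality for all θ<1, for the Poisson problem with Lagrange elements.
- Li [Li] recently proved rate optimality of maximum marking for the Poisson problem when refinement creates interior nodes on facets. With one bisection per marked element, that result loses a logarithmic factor.
- Diening, Kreuzer and Stevenson [DKS] proved instance optimality without coarsening for a *modified* maximum strategy, for linear elements and the Poisson problem in *two* dimensions. The extensions to Crouzeix–Raviart elements [KS] and to higher degree [IP] retain the modified strategy and two dimensions.

**What is new.** Theorem 1 proves instance optimality of the unmodified loop, for both classical marking rules and all their parameters. To our knowledge it is the first instance optimality theorem without coarsening in each of these cases: Dörfler marking, unmodified maximum marking, dimension at least three, nonsymmetric operators, and hierarchical splines. It also removes the logarithm in [Li]. Corollary 10 covers marking and refinement of basis functions, the viewpoint of [AMP].

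**Method.** We view a cell as the point (position, size) of hyperbolic space and show that its influence on other indicators decays exponentially with distance. This gives a version of the estimator concentration of [DS] that also says *where* the estimator is concentrated. For maximum marking we prove more: all cells that can be marked, on any mesh that is not yet accurate enough, lie in one set of optimal cardinality.

The exponential weights follow Combes and Thomas [CT], and the iterated Caccioppoli inequality follows Bebendorf and Hackbusch [BH]. The counting in Section 6 was suggested by Zhang's analysis of orthogonal matching pursuit [Z].

## 2. Setting and main theorem

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded polyhedral Lipschitz domain with initial mesh $T_0$. Let
$$Lv=-\operatorname{div}(A\nabla v)+\mathbf b\cdot\nabla v+a_0v .$$
Here $A$ is symmetric, uniformly positive definite and Lipschitz on each element of $T_0$, and $\mathbf b,\operatorname{div}\mathbf b,a_0\in L^\infty$. We assume that the bilinear form $a$ of $L$ is coercive on $H_0^1(\Omega)$. The adjoint $L^*$ then satisfies the same assumptions.

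For $f\in L^2(\Omega)$, let $u\in H_0^1(\Omega)$ solve $Lu=f$. Functions in $H^1_0(\Omega)$ are extended by zero. We write $\|\cdot\|_\omega$ and $\|\cdot\|_{1,\omega}$ for the $L^2(\omega)$ and $H^1(\omega)$ norms, and omit $\omega=\Omega$.

We treat two families $\mathbb T$ of meshes, with nested spaces $V_T\subset H_0^1(\Omega)$ of fixed degree $p\ge1$.

- **(FE)** Conforming simplicial meshes obtained by newest vertex bisection from a $T_0$ satisfying the matching condition of [S08], with Lagrange elements. The routine `refine` bisects each marked element once and restores conformity.
- **(HB)** Admissible hierarchical meshes of $\Omega=(0,1)^d$, with hierarchical B-splines and the routine `refine` of [GHP].

We write $T'\ge T$ if $T'$ refines $T$. Let $u_T\in V_T$ be the Galerkin solution, put $h_K=|K|^{1/d}$, and define
$$\eta(K;v)^2=h_K^2\|f-Lv\|_K^2+h_K\|[\![A\nabla v\cdot\nu]\!]\|^2_{\partial K\cap\Omega},\qquad \eta_T(K)=\eta(K;u_T).$$
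For sets of elements we sum the squares, and $\eta_T=\eta_T(T)$. The oscillation $\operatorname{osc}$ is defined in the same way, after subtracting from each element residual and each interface jump its $L^2$-projection onto polynomials of a fixed degree. The total error is
$$\mathcal E_T=\|u-u_T\|_1+\operatorname{osc}(T;u_T).$$
For $S\subset T$, let $N^n(S)$ be $S$ together with $n$ layers of touching elements of $T$.

The loop sets $T_{\ell+1}=\mathtt{refine}(T_\ell,M_\ell)$. We abbreviate $\eta_\ell=\eta_{T_\ell}$ and $\mathcal E_\ell=\mathcal E_{T_\ell}$. If $\eta_\ell=0$, the sequence is continued as a constant. Otherwise $M_\ell\subset T_\ell$ obeys one of the following rules, the same for all $\ell$. The parameters $\theta_0,\theta\in(0,1)$, $\mu\in(0,1]$, $\Lambda\ge1$ and $n\ge0$ are fixed but arbitrary.

- **(D)** $\eta_\ell(N^n(M_\ell))^2\ge\theta_0\eta_\ell^2$, and $\#M_\ell\le\Lambda\,\#S$ for every $S\subset T_\ell$ with $\eta_\ell(S)^2\ge\theta\eta_\ell^2$.
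- **(M)** $\emptyset\ne M_\ell\subset N^n(\{K:\eta_\ell(K)\ge\mu\max_{K'}\eta_\ell(K')\})$.

Standard Dörfler marking is (D) with $n=0$ and $\theta_0=\theta$. Standard maximum marking satisfies (M) with $n=0$.

**Theorem 1.** *In settings (FE) and (HB), under (D) or (M), there is a constant $C$ such that for all $f\in L^2(\Omega)$, all $J\in\mathbb T$ and all $\ell$,*
$$\mathcal E_\ell>\mathcal E_J\quad\Longrightarrow\quad \#T_{\ell+1}\le C\,\#J .$$
*In particular, $\mathcal E_\ell\le\mathcal E_J$ whenever $\#J<\#T_\ell/C$. For every $\tau>0$ the loop reaches $\mathcal E_\ell\le\tau$, and the first such mesh satisfies*
$$\#T_\ell\le C\min\{\#J:\ J\in\mathbb T,\ \mathcal E_J\le\tau\}.$$
*The constant depends only on $L$, $T_0$, the polynomial degrees and the marking parameters.*

If the coefficients and $f$ are piecewise polynomials on $T_0$, an oscillation of sufficiently high degree vanishes, and the theorem concerns the energy error alone. As in [DKS], we assume exact Galerkin solutions and count elements rather than arithmetic operations.

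Below, constants hidden in $\lesssim$ and $\simeq$ never depend on $f$ or on the meshes considered. We write $x\sim h$ for $h/2<x\le h$.

## 3. Preliminaries

### 3.1 Standard facts

We use the following properties of the meshes and spaces.

**(P1)** For $K,K'\in T$ we have $h_K\lesssim h_{K'}+\operatorname{dist}(K,K')$. Indeed, touching elements have comparable sizes, and elements not touching $K$ have distance $\gtrsim h_K$ from it.

**(P2)** The overlay $T\vee J$ of two meshes belongs to $\mathbb T$. So do the nested uniform refinements $T_k^{\rm uni}$, $k\ge0$, of mesh size $\simeq2^{-k}$.

**(P3)** A call to `refine` subdivides every marked element. For a fixed $\kappa\in(0,1)$, each resulting element $K'\subset K$ has $h_{K'}\ge\kappa h_K$. Moreover,
$$\#T_\ell-\#T_0\lesssim\sum_{k<\ell}\#M_k.$$

**(P4)** There are an integer $r\ge2$ and linear maps $\Pi_T:H_0^1(\Omega)\to V_T$ with the following properties. Put $Z_T=I-\Pi_T$ and $\omega_K=\bigcup N^r(K)$. Let $V_T(K)$ be the union of the spaces $V_{T'}$ over all $T'\ge T$ with $N^r(K)\subset T'$. Then
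$$|v|_K:=\|\nabla Z_Tv\|_K+h_K^{-1}\|Z_Tv\|_K\lesssim\|\nabla v\|_{\omega_K},\qquad |v|_K=0\ \text{ for }v\in V_T(K).$$

For (FE) see [S08, GSS, CKNS], and take the Scott–Zhang operator [SZ]. For (HB) see the verification of (M1), (R1)–(R5) and (S3)–(S6) in [GHP].

In [GHP] the bound in (P4) has the full $H^1$ norm of a patch on the right. It implies the stated form after enlarging $r$, as follows. Suppose a sufficiently large fixed patch of $K$ does not touch $\partial\Omega$. Expanding $1$ in the hierarchical basis and dropping the boundary functions gives an element of $V_T$ equal to $1$ on the original patch. We can therefore subtract the mean and use Poincaré's inequality. Otherwise Friedrichs' inequality applies on a larger patch.

We also use these standard properties of the estimator [V, CKNS, GHP].

**(E1)** $|\eta(K;v)-\eta(K;v')|\lesssim\|v-v'\|_{1,\omega_K}$ for $v,v'\in V_T$.

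**(E2)** Let $v\in V_T$. If an element of $T$, or a descendant of one, is subdivided, its contribution to the squared estimator of $v$ is multiplied by at most $2^{-1/d}$.

**(E3)** $\mathcal E_T\simeq\eta_T$, and $\eta_{T'}\lesssim\eta_T$ for $T'\ge T$.

Define the local best total error by
$$\beta_T(K)=\inf_{v\in V_T(K)}\big(\|u-v\|_{1,\omega_K}+\eta(N^1(K);v)\big).$$
Let $e=u-u_T$ and $\mathcal R=Le$. Let $\|\mathcal R\|_{-1,\omega_K}$ be the dual norm over test functions in $H^1_0(\Omega)$ that vanish outside $\omega_K$. Then
$$\eta_T(K)\lesssim\|\mathcal R\|_{-1,\omega_K}+h_K\|e\|_{1,\omega_K}+\beta_T(K).\tag{1}$$
To see this, use the oscillation of degree $dp$. The bubble function estimate gives
$$\eta_T(K)\lesssim\|\mathcal R\|_{-1,\omega_K}+\operatorname{osc}(N^1(K);u_T).$$
For $v\in V_T(K)$, freezing $A$ on each element and using inverse estimates gives
$$\operatorname{osc}(N^1(K);u_T)\lesssim\eta(N^1(K);v)+h_K\|u_T-v\|_{1,\omega_K}.$$
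The triangle inequality yields (1).

### 3.2 A metric on cells

A *cell* is an element of some mesh in $\mathbb T$. Let $\mathcal C$ be the set of all cells, and let $x_K$ be the barycenter of $K$. Define
$$D(K,K')^2=|x_K-x_{K'}|^2+h_K^2+h_{K'}^2,\qquad 2\cosh\varrho(K,K')=\frac{D(K,K')^2}{h_Kh_{K'}} .$$
Thus $\varrho$ is the hyperbolic distance between $(x_K,h_K)$ and $(x_{K'},h_{K'})$ in the upper half-space. For $X\subset\mathcal C$, let $X^R$ be the set of cells within distance $R$ of $X$.

A Euclidean ball of radius $D\ge h$ contains the barycenters of $\lesssim(D/h)^d$ cells with $h_K\sim h$. Hence
$$\#X^R\le C(R)\,\#X .\tag{2}$$
By (P1), $K'\in N^n(K)$ implies $\varrho(K,K')\le R_n$ for a constant $R_n$. Thus the patches $\omega_K$ of a mesh have bounded overlap. Each lies in a ball $B_K=B(x_K,Ch_K)$ that is independent of the mesh.

### 3.3 Linear convergence

**Lemma 2.** *Let $T^0\le T^1\le\cdots$ satisfy $\eta_{T^k}(N^n(T^k\setminus T^{k+1}))^2\ge\theta_0\eta_{T^k}^2$. Then $\eta_{T^{k+j}}\lesssim q^j\eta_{T^k}$ for a fixed $q<1$.*

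*Proof.* Feischl [F, Sections 3–5] proves the following for nested Galerkin solutions $u_k$ of a bounded, uniformly inf-sup stable problem. If
$$\|u-u_k\|_1\lesssim\tilde\eta_k,\qquad \tilde\eta_{k+j}\lesssim\tilde\eta_k,\qquad \tilde\eta_{k+1}^2\le q_0\tilde\eta_k^2+C\|u_{k+1}-u_k\|_1^2$$
with $q_0<1$, then $\tilde\eta_{k+j}\lesssim q^j\tilde\eta_k$. The constants depend only on those in the hypotheses. By (E3), it suffices to find $\tilde\eta_k\simeq\eta_{T^k}$ satisfying the third inequality.

We use a modified weight, in the spirit of [CFPP]. Let $j_k(K)$ count the cells within distance $R_n$ of $K$ that were subdivided in forming $T^k$. By (2), $j_k(K)\le\bar j$ for a constant $\bar j\ge1$. Put $\theta_1=2^{-1/(2d\bar j)}$ and
$$\tilde\eta_k^2=\sum_{K\in T^k}\theta_1^{\,j_k(K)}\eta_{T^k}(K)^2 .$$
Keep $u_k$ fixed and pass to $T^{k+1}$. No contribution increases. The contribution of a refined element is multiplied by at most $2^{-1/d}\theta_1^{-\bar j}\le\theta_1$, by (E2). The contribution of an unrefined element of $N^n(T^k\setminus T^{k+1})$ is also multiplied by at most $\theta_1$, since its count increases. The hypothesis, (E1) and Young's inequality finish the proof. ∎

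We will use Lemma 2 once for a load with an additional $L^2$ density on the interior facets of $T_0$. This density is subtracted from the jump term. Properties (E1), (E2), reliability and quasi-monotonicity hold with unchanged proofs, and hence so does the lemma.

For $J\in\mathbb T$ put $J_0=J$ and $J_{k+1}=\mathtt{refine}(J_k,J_k)$. Lemma 2 and (P3) give
$$\eta_{J_k}\lesssim q^k\eta_J,\qquad \#J_k\le\kappa^{-dk}\#J .\tag{3}$$

### 3.4 Cells finer than a comparison mesh

Fix a small $c_*>0$. Call a cell $K$ *$J$-fine* if $K\subset P$ for some $P\in J$ with $h_K\le c_*h_P$. Let $X_J$ be the set of all other cells. It consists of ancestors of elements of $J$ and of descendants of bounded depth, so
$$\#X_J\lesssim\#J .\tag{4}$$

Suppose that $K\in T$ is $J$-fine. If some $K'\in N^r(K)$ contained an element of $J$, then (P1) for $J$ would give $h_P\lesssim h_K$. This is impossible for small $c_*$. Thus every element of $N^r(K)$ lies inside an element of $J$, and so belongs to $T\vee J$. Therefore
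$$K\in T\text{ is $J$-fine}\quad\Longrightarrow\quad V_J\subset V_T(K).\tag{5}$$

**Lemma 3.** *For each $f$ and $J$ there is $\bar\beta:\mathcal C\to[0,\infty)$ with $\|\bar\beta\|_{\ell^2}\lesssim\eta_J$ such that $\beta_T(K)\le\bar\beta(K)$ for all $T\in\mathbb T$ and all $K\in T\setminus X_J$.*

*Proof.* Let $\mathcal C_k$, $k\ge0$, consist of the cells $K\subset P\in J$ with $\kappa^{k+1}<h_K/(c_*h_P)\le\kappa^k$. These sets partition $\mathcal C\setminus X_J$, and the cells of $\mathcal C_k$ are $J_k$-fine.

Let $\mathcal N_K$ be the union of the sets $N^1(K)$ over all meshes containing $K$. Put $\bar\beta=0$ on $X_J$, and
$$\bar\beta(K)=\|u-u_{J_k}\|_{1,B_K}+\eta(\mathcal N_K;u_{J_k})\qquad(K\in\mathcal C_k).$$
By (5), $\beta_T(K)\le\bar\beta(K)$.

Suppose that $K,K'\in\mathcal C_k$ and that $B_K$ meets $B_{K'}$. By (P1) and the smallness of $c_*$, their ancestors in $J$ have comparable sizes, so $h_K\simeq h_{K'}$. Hence the balls $B_K$, $K\in\mathcal C_k$, have bounded overlap.

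The sets $\mathcal N_K$ have bounded overlap by (2), and for $K\in\mathcal C_k$ they consist of descendants of elements of $J_k$. By (E2), the sum of $\eta(K';u_{J_k})^2$ over all such descendants is $\lesssim\eta_{J_k}^2$. Thus $\|\bar\beta\|_{\ell^2(\mathcal C_k)}\lesssim\eta_{J_k}$. Now sum over $k$ using (3). ∎

## 4. A mesh-independent majorant for the solution operator

For $K\in T$ define the seminorm
$$[v]_K=|v|_K+h_K\|v\|_{1,\omega_K}\lesssim\|v\|_{1,\omega_K}.$$
It depends on $T$. The operators and matrices constructed in this section do not. We write $\|\cdot\|_{\rm HS}$ for the Hilbert–Schmidt norm.

**Lemma 4.** *There are $\alpha\in(0,1]$ and $c_1>0$ with the following property. Let $B$ be a ball of radius $\delta\le\operatorname{diam}\Omega$, let $0<h\le c_1\delta$, and equip*
$$\mathcal H_B=\{H\in H_0^1(\Omega):LH=0\text{ in }\Omega\cap4B\}$$
*with the $H^1(\Omega)$ norm. There is a linear map $E:\mathcal H_B\to L^2(\mathbb R^d)^{2d+1}$ such that*
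$$\|E\|_{\rm HS}\lesssim(h/\delta)^\alpha\qquad\text{and}\qquad [H]_K\lesssim\|EH\|_{B_K}$$
*whenever $K\in T\in\mathbb T$, $h_K\le h$ and $B_K\subset B$.*

*Proof.* **Step 1: restriction to $3B$ is Hilbert–Schmidt.** Consider balls $B'\subset B''\subset4B$, concentric with $B$, whose radii differ by $\delta/(2d)$. Caccioppoli's inequality gives
$$\|H\|_{1,B'}\lesssim\delta^{-1}\|H\|_{B''}.$$
Take a grid of cubes of side $\delta/m$, with $m\ge2d^{3/2}$. If $H$ has mean zero on each of the $O(m^d)$ cubes meeting $4B$, Poincaré's inequality gives
$$\|H\|_{B'}\lesssim(\delta/m)\|\nabla H\|_{B''}.$$
Alternate these inequalities $d$ times between $3B$ and $4B$. We obtain $\|H\|_{1,3B}\lesssim m^{-d}\|H\|_1$ on a subspace of codimension $O(m^d)$. Hence the $j$-th singular value of the restriction $\mathcal H_B\to H^1(3B)$ is $\lesssim1/j$, and its Hilbert–Schmidt norm is $\lesssim1$.

**Step 2: approximation.** Choose $\chi\in C_c^\infty(2B)$ with $\chi=1$ on $B$ and $|\nabla^j\chi|\lesssim\delta^{-j}$ for $j\le2$. If $2B\subset\Omega$, let $\bar H$ be the mean of $H$ on $2B$. Otherwise let $\bar H=0$; in this case $|3B\setminus\Omega|\gtrsim\delta^d$, since $\Omega$ is Lipschitz. In both cases $w=H-\bar H$ satisfies $\|w\|_{2B}\lesssim\delta\|\nabla H\|_{3B}$.

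The function $y=\chi w$ belongs to $H_0^1(\Omega)$. For $v\in H^1_0(\Omega)$, the identity $a(H,\chi v)=0$ gives
$$a(y,v)=\int_\Omega wA\nabla\chi\cdot\nabla v+\int_\Omega\big(w\,\mathbf b\cdot\nabla\chi-A\nabla H\cdot\nabla\chi-a_0\bar H\chi\big)v .$$
Integrate the first term by parts on the elements of $T_0$ and use the multiplicative trace inequality. This shows that $Ly$ consists of a volume density $F$ and a density $F_\Sigma$ on the union $\Sigma$ of the interior facets of $T_0$, with
$$\|y\|_1+\delta\|F\|+\delta^{1/2}\|F_\Sigma\|_\Sigma\lesssim\|H\|_{1,3B}.$$
By (E1), the estimator for $y$ on a uniform mesh $T^{\rm uni}_{k_0}$ with $2^{-k_0}\simeq\delta$ is therefore $\lesssim\|H\|_{1,3B}$.

For small $c_1$ we can choose $k\ge k_0$ such that $2^{-k}\simeq h$ and every cell of size at most $h$ is $T_k^{\rm uni}$-fine. Let $y_k$ be the Galerkin approximation of $y$ on $T_k^{\rm uni}$. Lemma 2 and reliability give
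$$\|y-y_k\|_1\lesssim q^{k-k_0}\|H\|_{1,3B}\lesssim(h/\delta)^\alpha\|H\|_{1,3B}$$
for a fixed $\alpha\in(0,1]$.

**Step 3: the operator.** Define
$$EH=\big(\nabla(y-y_k),\ h1_BH,\ h1_B\nabla H\big).$$
This is linear in $H$, and $\|EH\|\lesssim(h/\delta)^\alpha\|H\|_{1,3B}$. Step 1 gives the Hilbert–Schmidt bound. For $K$ as in the statement, (5) and (P4) give
$$|H|_K=|H-y_k|_K\lesssim\|\nabla(y-y_k)\|_{\omega_K},$$
because $\nabla H=\nabla y$ on $B$. Hence $[H]_K\lesssim\|EH\|_{B_K}$. ∎

**Proposition 5.** *There are $s>0$ and a nonnegative matrix $g$ on $\mathcal C\times\mathcal C$ such that $g$ and $G(K,K')=e^{s\varrho(K,K')}g(K,K')$ have the following properties.*

*(a) Let $K,K'\in T\in\mathbb T$, and let $\lambda'$ be a linear functional on $H^1_0(\Omega)$ with $|\lambda'(v)|\le[v]_{K'}$. Then $[L^{-1}\lambda']_K\le g(K,K')$. Moreover, $g(K,K')\ge1$ if $\omega_K\cap\omega_{K'}\ne\emptyset$.*

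*(b) $G$ is bounded on $\ell^2(\mathcal C)$.*

*(c) For every dyadic cube $Q$ of side $D$,*
$$\sum_{x_K\in Q,\ D(K,K')\sim D}G(K,K')^2\lesssim1.$$

*Proof.* Partition the pairs $(K,K')$ into blocks given by
$$h_K\sim h,\qquad h_{K'}\sim h',\qquad D(K,K')\sim D,\qquad x_K\in Q,$$
where $h,h'\le D$ are powers of two and $Q$ is a half-open dyadic cube of side $D$. We construct $g$ satisfying (a) and
$$\sum_{\rm block}g(K,K')^2\lesssim\big(\min(h,h')/D\big)^{2\alpha}.\tag{6}$$
Let $c_0>0$ be a small constant.

*Case 1: $\min(h,h')>c_0D$.* The block has boundedly many entries. Since $L^{-1}$ is bounded, a sufficiently large constant $g\ge1$ works.

*Case 2: $h\le h'$ and $h\le c_0D$.* If $K,K'$ belong to one mesh and $K''\in N^r(K')$, then (P1) gives $h_{K'}\simeq h_{K''}\lesssim h_K+\operatorname{dist}(x_K,K'')$. Consequently $D\lesssim h_K+\operatorname{dist}(x_K,K'')$. For small $c_0$ this yields
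$$\operatorname{dist}(x_K,\omega_{K'})\ge c_2D,$$
with $c_2\in(0,1]$ independent of $c_0$.

Cover $Q$ by boundedly many balls $\frac12B$, where $B$ has radius $\delta=c_2D/5$. Assign to each $K$ one ball with $x_K\in\frac12B$. For small $c_0$ we have $h\le c_1\delta$, $B_K\subset B$ and $\omega_{K'}\cap4B=\emptyset$. In particular, the two patches are disjoint.

Define a bounded operator $S:L^2(\Omega\setminus4B)^{1+d}\to\mathcal H_B$ by
$$a(SF,v)=\int_{\Omega\setminus4B}F\cdot(v,\nabla v).$$
By Hahn–Banach, a functional $\lambda'$ as in (a) is represented by some $F$ supported in $\omega_{K'}$ with $\|F\|\lesssim1$. With $E$ from Lemma 4, property (a) therefore holds for
$$g(K,K')=C\,\|1_{B_K}\,E\,S\,1_{B_{K'}}\|_{\rm HS}.$$
The balls $B_K$ with $h_K\sim h$ have bounded overlap, as do the balls $B_{K'}$ with $h_{K'}\sim h'$. Thus the squared entries assigned to $B$ sum to $\lesssim\|ES\|_{\rm HS}^2\lesssim(h/D)^{2\alpha}$. This proves (6).

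*Case 3: $h'<h$ and $h'\le c_0D$.* By Hahn–Banach there is a functional $\lambda$ with $|\lambda|\le[\cdot]_K$ such that
$$[L^{-1}\lambda']_K=\lambda(L^{-1}\lambda')=\lambda'\big((L^*)^{-1}\lambda\big)\le[(L^*)^{-1}\lambda]_{K'}.$$
Apply Case 2 to $L^*$, exchanging $K$ and $K'$ and covering $3Q$ instead of $Q$.

Now take $s=\alpha/4$. Since $e^\varrho\le4D^2/(hh')$ on a block, (6) gives
$$\sum_{\rm block}G(K,K')^2\lesssim(hh'/D^2)^{\alpha/2}.$$
Summing over $h,h'\le D$ proves (c).

For (b), fix the ratios $h/D=2^{-i}$ and $h'/D=2^{-i'}$. Each row meets at most one block with these ratios, and each column meets boundedly many. This part of $G$ thus has operator norm $\lesssim2^{-(i+i')\alpha/4}$. Sum over $i,i'\ge0$. ∎

## 5. Locality of the indicators

Let $\boldsymbol\eta_T$ be the vector of indicators on $T$, extended by zero to $\mathcal C$. We write $g(x)$ and $G(x)$ for matrix-vector products.

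**Theorem 6.** *There is $\sigma\in(0,s]$ such that, for all $T\in\mathbb T$ and $\emptyset\ne U\subset W\subset T$, the weight $\phi=e^{-\sigma\varrho(\cdot,U)}$ satisfies*
$$\eta_T(U)\lesssim\big\|\phi\cdot\big(\beta_T+g(\boldsymbol\eta_T1_{T\setminus W})\big)\big\|_{\ell^2(W)} .$$

*Proof.* Galerkin orthogonality and integration by parts give $\mathcal R=\sum_{K\in T}\mathcal R_K$, where
$$\mathcal R_K(v)=\int_K(f-Lu_T)\,Z_Tv-\frac12\int_{\partial K\cap\Omega}[\![A\nabla u_T\cdot\nu]\!]\,Z_Tv .$$
By the trace inequality, $|\mathcal R_K(v)|\lesssim\eta_T(K)|v|_K$. By (P4), $|e|_K=|u-v|_K$ for every $v\in V_T(K)$, and so $|e|_K\lesssim\beta_T(K)$.

Put $\psi=\phi1_W$ and
$$z=L^{-1}\sum_{K\in T}\psi(K)\mathcal R_K,\qquad \gamma(K)=\sum_{K'\in T}g(K,K')\,|\psi(K')-\psi(K)|\,\eta_T(K').$$
For each $K\in T$,
$$L(z-\psi(K)e)=\sum_{K'\in T}(\psi(K')-\psi(K))\mathcal R_{K'}.\tag{7}$$
Proposition 5(a) therefore gives
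$$[z-\psi(K)e]_K\lesssim\gamma(K).\tag{8}$$
Let $\Theta_1=\|\psi\boldsymbol\eta_T\|_{\ell^2}$ and $\Theta_2=\|\psi\beta_T+\gamma\|_{\ell^2(W)}$. By (8), $|z|_K\lesssim\psi(K)\beta_T(K)+\gamma(K)$. Coercivity then yields
$$\|z\|_1^2\lesssim a(z,z)=\sum_{K\in W}\psi(K)\mathcal R_K(z)\lesssim\Theta_1\Theta_2 .\tag{9}$$

Next, test (7) with a function vanishing outside $\omega_K$. Only those $K'$ with $\omega_{K'}\cap\omega_K\ne\emptyset$ contribute, and for them $g(K,K')\ge1$. Together with (8), this gives
$$\psi(K)\big(\|\mathcal R\|_{-1,\omega_K}+h_K\|e\|_{1,\omega_K}\big)\lesssim\|z\|_{1,\omega_K}+\gamma(K).$$
Insert this into (1), square, and sum over $W$. We obtain $\Theta_1\lesssim\|z\|_1+\Theta_2$. By (9), $\Theta_1\lesssim\Theta_2$, with a constant independent of $\sigma$.

Finally, for $0<\sigma\le s$,
$$|\phi(K)-\phi(K')|\le(e^{\sigma\varrho(K,K')}-1)\phi(K')\le\frac\sigma s\,e^{s\varrho(K,K')}\phi(K').$$
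Hence, on $W$,
$$\gamma\le\frac\sigma s\,G(\psi\boldsymbol\eta_T)+\phi\cdot g(\boldsymbol\eta_T1_{T\setminus W}).$$
The first term has norm at most $(\sigma/s)\|G\|\Theta_1$, so it is absorbed when $\sigma$ is small. Since $\eta_T(U)\le\Theta_1$, the theorem follows. ∎

From now on $\sigma$ is fixed. The triangle inequality for $\varrho$ gives
$$\phi(K)g(K,K')\le G(K,K')\phi(K').\tag{10}$$

**Corollary 7.** *There is $C_0$ such that for all $R\ge0$, all $J,T\in\mathbb T$ and all $T'\ge T$,*
$$\eta_T(T\setminus X_J^R)\le C_0(\eta_J+e^{-\sigma R}\eta_T),\tag{11}$$
$$\eta_T\big(T\setminus(T\setminus T')^R\big)\le C_0(\eta_{T'}+e^{-\sigma R}\eta_T).\tag{12}$$

*Proof.* For $X\subset\mathcal C$, apply Theorem 6 with $W=T\setminus X$ and $U=T\setminus X^R$, which we may assume nonempty. Since $\phi\le e^{-\sigma R}$ on $X$, (10) gives
$$\eta_T(T\setminus X^R)\lesssim\|\beta_T\|_{\ell^2(T\setminus X)}+e^{-\sigma R}\eta_T .$$
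For $X=X_J$, Lemma 3 yields (11).

For $X=N^r(T\setminus T')$, we have $u_{T'}\in V_T(K)$ whenever $K\in T\setminus X$. Hence $\|\beta_T\|_{\ell^2(T\setminus X)}\lesssim\eta_{T'}$. Since $X\subset(T\setminus T')^{R_r}$, we get (12) for $R\ge R_r$. For smaller $R$ it holds after enlarging $C_0$. ∎

## 6. Dörfler marking

**Proposition 8.** *Under (D) there is $\varepsilon>0$ such that, for every $f$ and $J\in\mathbb T$,*
$$\sum_{\ell:\ \eta_J<\varepsilon\eta_\ell}\#M_\ell\lesssim\#J .\tag{13}$$

*Proof.* Choose $\varepsilon$ with $4C_0\varepsilon\le\sqrt{1-\theta}$, and $R$ with $e^{-\sigma R}\le\varepsilon$. By Lemma 2 there is a fixed $j$ such that $\eta_{\ell+j}\le\varepsilon\eta_\ell$ for all $\ell$. Put
$$S_\ell=T_\ell\cap X_J^R\cap(T_\ell\setminus T_{\ell+j})^R .$$
If $\eta_J<\varepsilon\eta_\ell$, then (11) and (12) give $\eta_\ell(T_\ell\setminus S_\ell)\le4C_0\varepsilon\eta_\ell$. Thus $\eta_\ell(S_\ell)^2\ge\theta\eta_\ell^2$, and (D) gives $\#M_\ell\le\Lambda\#S_\ell$.

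A cell is subdivided at most once, so it belongs to $T_\ell\setminus T_{\ell+j}$ for at most $j$ values of $\ell$. By (2), each cell belongs to at most $jC(R)$ of the sets $S_\ell$. All these sets lie in $X_J^R$. Therefore, by (2) and (4),
$$\sum_\ell\#S_\ell\le jC(R)\,\#X_J^R\lesssim\#J .\qquad∎$$

## 7. Maximum marking

The next theorem makes no reference to an adaptive sequence.

**Theorem 9.** *There is $\varepsilon_0>0$ with the following property. For every $\mu\in(0,1]$, every $f$ and every $J\in\mathbb T$, there is a set $Y\subset\mathcal C$ with $\#Y\le C(\mu)\#J$ such that*
$$\{K\in T:\eta_T(K)\ge\mu\max_{K'\in T}\eta_T(K')\}\subset Y$$
*for all $T\in\mathbb T$ with $\eta_J<\varepsilon_0\eta_T$.*

*Proof.* Call an object *fixed* if it does not depend on $T$. It may depend on $f$ and $J$.

**Step 1: normalization.** Let $t=\max_K\eta_T(K)>0$. For a large constant $R$ and small $\varepsilon_0$, (11) gives
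$$\eta_T\le2\eta_T(T\cap X_J^R)\lesssim t\sqrt{\#J}.$$
After decreasing $\varepsilon_0$, we thus have $\eta_J\le t\sqrt{\#J}$. Put
$$\xi=t^{-1}\boldsymbol\eta_T1_{\mathcal C\setminus X_J},\qquad \zeta=\frac{\sqrt{\#J}}{\eta_J}\,\bar\beta+g(1_{X_J}).$$
If $\eta_J=0$, then $\bar\beta=0$ and we omit the first term of $\zeta$. We have $0\le\xi\le1$. The vector $\zeta$ is fixed, it satisfies $\|\zeta\|_{\ell^2}^2\lesssim\#J$, and
$$t^{-1}\big(\beta_T+g(\boldsymbol\eta_T1_{X_J})\big)\le\zeta\quad\text{on }T\setminus X_J .\tag{14}$$

**Step 2: dyadic boxes.** Let $Q$ range over all dyadic cubes in $\mathbb R^d$. Write $h_Q$ for the side length of $Q$ and $Q^j$ for its $j$-th ancestor. For $i\ge0$ define
$$\mathcal B(Q)=\{K\in\mathcal C:x_K\in3Q,\ h_K\le h_Q\},\qquad \mathcal B_i(Q)=\{K\in\mathcal B(Q):h_K\sim2^{-i}h_Q\},$$
$$m_i(Q)=\sum_{K\in\mathcal B_i(Q)}\xi(K)^2,\qquad m=\sum_{i\ge0}4^{-\sigma i}m_i .$$
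Since $\xi\le1$,
$$m_i(Q)\le\#\mathcal B_i(Q)\lesssim2^{id}.\tag{15}$$

The sets $\mathcal B(Q^j)$ increase with $j$ and exhaust $\mathcal C$. For $j\ge2$ put $\mathcal A_j(Q)=\mathcal B(Q^j)\setminus\mathcal B(Q^{j-1})$. A cell of $\mathcal A_j(Q)$ either has size greater than $2^{j-1}h_Q$ or has its barycenter outside $3Q^{j-1}$. Therefore
$$D(K,K')\simeq2^jh_Q\qquad\text{for }K\in\mathcal B(Q^{j-2}),\ K'\in\mathcal A_j(Q).\tag{16}$$

Let $G_{Q,j}$ be the submatrix of $G$ with rows $\mathcal B(Q^1)$ and columns $\mathcal A_j(Q)$. Define a fixed positive operator on functions of dyadic cubes by
$$(\mathcal Kx)(Q)=\sum_{j\ge2}2^{-\sigma j}\|G_{Q,j}\|^2\,x(Q^j).$$
It is bounded on $\ell^\infty$, since $\|G_{Q,j}\|\le\|G\|$. It is also bounded on $\ell^1$, because
$$\sum_{Q:\,Q^j=Q'}\|G_{Q,j}\|^2\lesssim1\quad\text{for all }Q'\text{ and }j\ge2.$$
For $j=2$ this sum has only $4^d$ terms. For $j\ge3$, bound the operator norms by Hilbert–Schmidt norms. Each cell lies in boundedly many of the sets $\mathcal B(Q^1)$ at a given scale. By (16), every entry involved has $x_K\in3Q'$ and $D(K,K')\simeq h_{Q'}$. Boundedly many applications of Proposition 5(c) give the claim.

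**Step 3: a recursion.** Apply Theorem 6 with
$$U=(T\cap\mathcal B_i(Q))\setminus X_J,\qquad W=(T\cap\mathcal B(Q^1))\setminus X_J .$$
We may assume $U\ne\emptyset$, since otherwise $m_i(Q)=0$. By (14) and (10),
$$m_i(Q)^{1/2}\lesssim\|\phi\zeta\|_{\ell^2(\mathcal B(Q^1))}+\sum_{j\ge2}\|G_{Q,j}\|\,\|\phi\xi\|_{\ell^2(\mathcal A_j(Q))}.\tag{17}$$

Since $\varrho(K,K')\ge|\log(h_K/h_{K'})|$, the square of the first term is at most a constant times the fixed quantity
$$w_i(Q)=\sum_{K\in\mathcal B(Q^1)}\min\Big(\frac{2^ih_K}{h_Q},\frac{h_Q}{2^ih_K}\Big)^{2\sigma}\zeta(K)^2 .$$
Each cell occurs for boundedly many cubes per scale, and the weights are summable over scales. Thus $\|w_i\|_{\ell^1}\lesssim\#J$, uniformly in $i$.

For $K'\in\mathcal A_j(Q)$, (16) gives
$$\phi(K')\lesssim\Big(\frac{2^{-i}h_Q\,h_{K'}}{(2^jh_Q)^2}\Big)^\sigma=2^{-\sigma(i+j)}\Big(\frac{h_{K'}}{h_{Q^j}}\Big)^\sigma .$$
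Hence $\|\phi\xi\|_{\ell^2(\mathcal A_j(Q))}\lesssim2^{-\sigma(i+j)}m(Q^j)^{1/2}$. Applying Cauchy–Schwarz to the sum in (17), we obtain
$$m_i\le C_1\big(w_i+4^{-\sigma i}\mathcal Km\big)\qquad(i\ge0).\tag{18}$$

**Step 4: solving the recursion.** Choose $c>0$ such that $c\mathcal K$ has norm at most $1/2$ on both $\ell^1$ and $\ell^\infty$. Choose $i_0$ with $C_1\sum_{i>i_0}16^{-\sigma i}\le c$. Use (15) for $i\le i_0$ and (18) for $i>i_0$. This gives
$$m\le C_2+w+c\mathcal Km,\qquad w=C_1\sum_i4^{-\sigma i}w_i .$$
The function $m$ is bounded, since $m\le\#T$. Iterating the inequality therefore yields
$$m\le2C_2+\hat w,\qquad \hat w=\sum_{k\ge0}(c\mathcal K)^kw .$$
Here $\hat w$ is fixed and $\|\hat w\|_{\ell^1}\lesssim\#J$. Inserting this into (18) gives
$$m_i\le C_3\,4^{-\sigma i}+\hat w_i,\tag{19}$$
where $\hat w_i=C_1(w_i+\mathcal K\hat w)$ is fixed and $\|\hat w_i\|_{\ell^1}\lesssim\#J$.

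**Step 5: the set $Y$.** Choose $i=i(\mu)$ with $C_34^{-\sigma i}\le\mu^2/2$, and put
$$Y=X_J\ \cup\bigcup_{Q:\ \hat w_i(Q)\ge\mu^2/2}\mathcal B_i(Q).$$
This set is fixed. By Chebyshev's inequality, (15) and (4), $\#Y\lesssim2^{id}\mu^{-2}\#J$.

Let $K\in T\setminus X_J$ satisfy $\eta_T(K)\ge\mu t$, and choose $Q$ with $K\in\mathcal B_i(Q)$. Then $m_i(Q)\ge\mu^2$. By (19), $\hat w_i(Q)\ge\mu^2/2$, so $K\in Y$. ∎

## 8. Proof of Theorem 1

We first note that (13) also holds under (M), with $\varepsilon=\varepsilon_0$. By Theorem 9, every set $M_\ell$ in that sum lies in $Y^{R_n}$. These sets are pairwise disjoint, because marked cells are subdivided. By (2), the sum is at most $\#Y^{R_n}\lesssim\#J$.

Now assume either rule, and let $\mathcal E_\ell>\mathcal E_J$. By (E3), there is a constant $C'$ with $\eta_J<C'\eta_k$ for all $k\le\ell$. By (3), there is an integer $j$, independent of $f$, $J$ and $\ell$, such that $\eta_{J_j}<\varepsilon\eta_k$ for all $k\le\ell$. Apply (13) to $J_j$ and use (P3):
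$$\#T_{\ell+1}\lesssim\#T_0+\sum_{k\le\ell}\#M_k\lesssim\#J_j\lesssim\#J .$$
This proves the main implication.

Given $\tau>0$, meshes with $\mathcal E_J\le\tau$ exist by (3). Choose one of minimal cardinality. As long as $\mathcal E_\ell>\tau$, we have $\#T_\ell<\#T_{\ell+1}\le C\#J$. Hence the tolerance is reached, and the first mesh that reaches it has at most $C\#J$ elements. ∎

## 9. Marking B-splines

In setting (HB), let $\varphi$ range over the hierarchical B-spline basis of $T$, including the boundary functions. Let $T(\varphi)$ be the set of elements in the support of $\varphi$. These sets have bounded cardinality and bounded overlap, and they cover $T$ [GHP].

Consider function indicators $\hat\eta(\varphi)\ge0$ such that
$$\hat\eta(\varphi)\lesssim\eta_T(T(\varphi)),\qquad \eta_T(K)^2\lesssim\sum_{\varphi:\,K\in T(\varphi)}\hat\eta(\varphi)^2 .\tag{20}$$
An example is $\hat\eta(\varphi)=\eta_T(T(\varphi))$. To *refine* $\varphi$, pass to `refine` the elements of $T(\varphi)$ that have the level of $\varphi$. There is at least one such element, and subdividing them all removes $\varphi$ from the basis.

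**Corollary 10.** *Theorem 1 holds if B-splines are marked and refined, using the indicators $\hat\eta$ and either Dörfler marking of almost minimal cardinality with any parameter $\vartheta\in(0,1)$, or maximum marking with any parameter $\vartheta\in(0,1]$.*

*Proof.* Let $M$ be the resulting set of elements. There is a constant $n$ such that $T(\varphi)\subset N^n(K)$ for all $K\in T(\varphi)$. By (20), $\sum_\varphi\hat\eta(\varphi)^2\simeq\eta_T^2$.

For Dörfler marking, $\eta_T(N^n(M))^2\gtrsim\vartheta\eta_T^2$. Suppose that $\eta_T(S)^2\ge\theta\eta_T^2$. The functions with $T(\varphi)\cap S=\emptyset$ then carry at most a fraction $C(1-\theta)$ of $\sum_\varphi\hat\eta(\varphi)^2$. Choose $\theta<1$ with $C(1-\theta)\le1-\vartheta$. The remaining $O(\#S)$ functions satisfy the bulk criterion, so $\#M\lesssim\#S$. Thus (D) holds.

For maximum marking, (20) shows that the support of each marked function contains an element $K$ with $\eta_T(K)\gtrsim\vartheta\max_{K'}\eta_T(K')$. Thus (M) holds. ∎

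The same argument applies to indicators that are elementwise equivalent to $\eta_T$. This covers isogeometric discretizations on mapped domains. A bi-Lipschitz geometry map that is $C^2$ on each closed element of $T_0$ pulls the problem back to one satisfying the assumptions of Section 2, and the physical and pulled-back indicators are elementwise equivalent.
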